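\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\Hom}{\mathrm{Hom}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Restrictions of unitary representations to lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product $G$ of simple
groups over local fields. We show that $\Gamma$ and $G$ generate the
same von Neumann algebra in a unitary representation exactly when the
representation is disjoint from $L^2(G)$. In characteristic zero, the
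$C^*$-algebra generated by $\Gamma$ in an irreducible representation
of $G$ contains the compact operators exactly when the representation
is not tempered. Consequently every such lattice has a continuum of
infinite characters.
\end{abstract}

\subjclass[2020]{Primary 22D10; Secondary 22E40, 22E50, 22D25}
\keywords{Lattices; unitary representations; compact operators;
infinite characters}

\maketitle

\section{Introduction}

Let $\pi$ be a unitary representation of a semisimple group $G$, and
let $\Gamma$ be an irreducible lattice in $G$. The operators
$\pi(\gamma)$, $\gamma\in\Gamma$, generate a von Neumann algebra
$\pi(\Gamma)''$ and a $C^*$-algebra $C^*_\pi(\Gamma)$. One would like
to know how much of $\pi$ can be recovered from each of them.

For a simple Lie group, M.~Cowling and T.~Steger (\cite{CS}) proved
that an irreducible $\pi$ which is not square integrable remains
irreducible on $\Gamma$, and is determined by its restriction.
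B.~Bekka and Cowling (\cite{BC}) obtained an analogue for rational
points in adelic groups. The algebras $C^*_\pi(\Gamma)$ were studied
in \cite{BCH,BV,Be97}.

A property much stronger than irreducibility is that
$C^*_\pi(\Gamma)$ contains all compact operators. If this holds and
$\dim\pi=\infty$, then $\mathrm{Tr}\circ\pi$ is an infinite character
of $\Gamma$ of type I, in the sense of \cite[\S6.7, \S17.1]{Di}. The
finite characters of lattices in simple Lie groups of higher rank have
been classified (see \cite{BH}), but few infinite ones are known.
Answering a question of J.~Rosenberg, Bekka (\cite{Be19}) constructed
infinite characters of $GL_n(\mathbb{Q})$. He also found uncountably
many for large classes of groups acting on trees, and infinitely many
for $SL_n(\mathbb{Z})$, $n\ge3$. R.~Boutonnet (\cite{Bo}) later found
uncountably many of type II for $SL_n(\mathbb{Z})$. The constructions
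in higher rank rely on induction from suitable large subgroups (see
also \cite{BK}), and so do not apply to a general cocompact lattice.

We answer both questions about $\pi$ below. The group $G$ is a finite
product of simply connected isotropic almost simple groups over local
fields of any characteristic; see the notations at the end of this
section.

\medskip
\textbf{Theorem 1} (Theorem \ref{thm:vn}). For a unitary
representation $\pi$ of $G$, not necessarily irreducible, the
following are equivalent.
\begin{enumerate}
\item[(i)] $\pi$ is disjoint from the regular representation of $G$.
\item[(ii)] $\Hom_\Gamma(\pi,\sigma)=\Hom_G(\pi,\sigma)$ for every
unitary representation $\sigma$ of $G$.
\item[(iii)] $\pi(\Gamma)''=\pi(G)''$.
\end{enumerate}
In particular, the theorem of Cowling and Steger holds over all local
fields, and for all irreducible lattices in products.

\medskip
\textbf{Theorem 2} (Theorem \ref{thm:general}). Assume that the local
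fields have characteristic zero, and let $\pi$ be an irreducible
unitary representation of $G$. Then $C^*_\pi(\Gamma)$ contains the
compact operators if and only if $\pi$ is not tempered.

\medskip
It follows that $\Gamma$ has a continuum of infinite characters of
type I (Corollary \ref{cor:char}). This applies to $SL_n(\mathbb{Z})$
and to every cocompact lattice in $SL_n(\mathbb{R})$ or
$SL_n(\mathbb{Q}_p)$.

The tool for Theorem 2 is a sampling formula, which compares a sum
over $\Gamma$ with an integral over $G$. It has the following
consequence, where $R_0$ is the representation of $G$ on the functions
of mean zero in $L^2(G/\Gamma)$.

\medskip
\textbf{Theorem 3} (Corollary \ref{cor:sampling}). Let $\pi$ be a
unitary representation of $G$ and let $a\in C^*(G)$. If
$(R_0\otimes\pi)(a)=0$, then $\pi(a)\in C^*_\pi(\Gamma)$.

\medskip
The idea of comparing the decay of $\pi$ with that of $R_0\otimes\pi$
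is due to Cowling and Steger. The filtration of the unitary dual by
decay has been developed by E.~Samei and M.~Wiersma (\cite{SW}),
U.~Bader and R.~Sauer (\cite{BS}), and Y.~Gorfine (\cite{Go}). For one
simple $p$-adic group in characteristic zero, irreducibility of the
restriction can be obtained by combining the argument of \cite{CS}
with \cite{Go}. Theorem 1 goes further in that it characterizes all
representations with property (iii), and its proof needs no spectral
gap.

Theorem 2 does use a spectral gap. In positive characteristic we prove
its ``only if'' part in general, but its ``if'' part only under the
decay hypothesis of Proposition \ref{prop:compact}.

Section 2 collects what we need on decay of matrix coefficients, and
Theorem 1 is proved in section 3. The sampling formula is the subject
of section 4. Tempered representations are treated in section 5.
Theorem 2 is proved for one simple factor in section 6, and for
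products in section 7.

\medskip
\textbf{Notations.}

\medskip
For $1\le i\le r$, let $k_i$ be a local field, archimedean or not. Let
$G_i$ be the group of $k_i$-points of a connected, simply connected,
absolutely almost simple, isotropic $k_i$-group. Put
$G=G_1\times\cdots\times G_r$. Fix a minimal parabolic subgroup
$P=\prod P_i$ and a maximal compact subgroup $K=\prod K_i$, special at
the non-archimedean factors, so that $G=KP$.

Throughout, $\Gamma$ is a lattice in $G$ which is irreducible, in the
sense that $G_i\Gamma$ is dense in $G$ for every $i$. This is no
condition when $r=1$. Haar measure is normalized by
$\mathrm{vol}(G/\Gamma)=1$.

Representations are unitary and continuous, and $\pi$ acts on a
separable Hilbert space $\CH_\pi$. We write $\CK(\CH_\pi)$ for the
compact operators and $\prec$ for weak containment. The regular
representation of $G$ is $\lambda$. We call $\pi$ tempered if
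$\pi\prec\lambda$, and disjoint from $\lambda$ if
$\Hom_G(\pi,\lambda)=0$. The representation on $L^2(G/\Gamma)$ is
$R=1\oplus R_0$. Since $G_i$ is normal and $G_i\Gamma$ is dense, $R_0$
has no nonzero $G_i$-fixed vector.

We use the following standard facts.
\begin{enumerate}
\item[(F1)] Every proper normal subgroup of $G_i$ lies in its finite
center (\cite[I.1.5, I.2.3]{Ma}). Hence $G$ has no proper subgroup of
finite index, and lattices commensurable with $\Gamma$ are
irreducible.
\item[(F2)] Every irreducible representation $\pi$ of $G$ is a tensor
product of irreducible representations of the $G_i$, and
$\pi(C^*(G))=\CK(\CH_\pi)$ (Harish-Chandra; Bernstein \cite{Ber}).
\item[(F3)] The coefficients of a nontrivial irreducible
representation of $G_i$ vanish at infinity. Its $K_i$-finite
coefficients lie in $L^p(G_i)$ for some $p<\infty$ depending on the
representation (\cite{HM,Co,BW}).
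\end{enumerate}

\section{Integrability exponents}

The results of this section are variants of those in \cite{CHH,SW,Go}.
We include proofs because we need them in every characteristic, with
constants independent of the representation.

Let $H$ be $G$ or one of the $G_i$, and write $K$ for its chosen
maximal compact subgroup. For a continuous function $f$ on $H$, put
\[
f^\sharp(g)=\max_{k,k'\in K}|f(kgk')|.
\]
The exponent conjugate to $q$ is denoted by $q'$.

By Herz's majorization principle, convolution by a bi-$K$-invariant
function $F$ has norm at most $\int|F|\,\Xi$ on $L^2(H)$. Here $\Xi$
is Harish-Chandra's function, which lies in $L^q(H)$ for all $q>2$
(see \cite{CHH} and \cite[II.1]{Wa}). Thus
$\|F*u\|_2\le C_s\|F\|_s\|u\|_2$ for $1\le s<2$. Bilinear
interpolation with $\|F*u\|_1\le\|F\|_1\|u\|_1$, together with
$|f*u|\le f^\sharp*|u|$, gives
\begin{equation}\label{eq:KS}
\|f*u\|_t\le C_{s,t}\|f^\sharp\|_s\|u\|_t,
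\qquad f\in C_c(H),\quad 1\le s<t\le2.
\end{equation}

\begin{lemma}\label{lem:equiv}
Let $2\le p<\infty$. There are constants $C(p,q)$, depending only on
$H,p,q$, such that the following are equivalent for a representation
$\pi$ of $H$.
\begin{enumerate}
\item[(a)] For every $q>p$, the vectors $v$ with
$\langle\pi(\cdot)v,v\rangle\in L^q(H)$ span a dense subspace.
\item[(b)] For every $q>p$ and $f\in C_c(H)$, we have
$\|\pi(f)\|\le C(p,q)\|f^\sharp\|_{q'}$.
\item[(c)] For every $q>p$, all $K$-finite coefficients of $\pi$ lie
in $L^q(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a). Put $q_1=(p+q)/2$, $C(p,q)=C_{q',q_1'}$,
$B=C(p,q)\|f^\sharp\|_{q'}$ and $h=f^**f$. If
$c=\langle\pi(\cdot)v,v\rangle$ lies in $L^{q_1}$, then by
\eqref{eq:KS}
\[
\langle\pi(h)^nv,v\rangle\le\|h^{*n}\|_{q_1'}\|c\|_{q_1}
\le B^{2n-2}\|h\|_{q_1'}\|c\|_{q_1},\qquad n\ge1.
\]
So $v$ lies in the spectral subspace of $\pi(h)$ for the interval
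$[0,B^2]$. Such vectors span a dense subspace, and (b) follows.

Assume (b), and let $c$ be a $K$-finite coefficient. As $g$ varies,
the functions $(k,k')\mapsto c(kgk')$ stay in one finite dimensional
space. Hence there is $D$, independent of $g$, with
\[
c^\sharp(g)^q\le D\int_{K\times K}|c(kgk')|^q\,dk\,dk'.
\]
Take a bi-$K$-invariant $\eta\in C_c(H)$ with $0\le\eta\le1$, and
apply (b) to $f=\eta\,\bar c\,|c|^{q-2}$. With $D'$ independent of
$\eta$, we get
\[
\int\eta|c|^q\le D'\Big(\int\eta\,(c^\sharp)^q\Big)^{1/q'}
\le D'\Big(D\int\eta|c|^q\Big)^{1/q'}.
\]
So $\int\eta|c|^q$ is bounded independently of $\eta$, which proves
(c). Finally (c) implies (a), as $K$-finite vectors are dense.
\end{proof}

\begin{definition}
Let $e(\pi)\in[0,1/2]$ be the supremum of the numbers $1/p$ for which
the conditions of Lemma \ref{lem:equiv} hold, and put $e(\pi)=0$ if
there is no such $p$. For a representation $\pi$ of $G$, put
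$e_i(\pi)=e(\pi|_{G_i})$.
\end{definition}

By (c), the conditions hold for $p$ if and only if $e(\pi)\ge1/p$.

\begin{lemma}\label{lem:prop}
Let $\pi,\rho$ be representations of $H$.
\begin{enumerate}
\item If $\pi\prec\rho$, then $e(\pi)\ge e(\rho)$. The closed span of
a family of subrepresentations with $e\ge t$ has $e\ge t$.
\item $e(\rho\otimes\pi)\ge\min(1/2,\,e(\rho)+e(\pi))$.
\item If $e(\rho)+e(\pi)>1/2$, then $\rho\otimes\pi$ is the closed
span of subrepresentations which embed in $L^2(H)$.
\item $\pi$ is tempered if and only if $e(\pi)=1/2$.
\item If $H=G$, then $e(\pi)\ge\min_i e_i(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two assertions in (1) follow from (b) and (a), respectively. For
(2), apply (c) and H\"older's inequality to tensor products of
$K$-finite vectors, and then use (a). In case (3), the diagonal
coefficients of these vectors lie in $L^2(H)$. By Godement's theorem
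(\cite[13.8.6]{Di}), each of them generates a subrepresentation of
$L^2(H)$.

The regular representation satisfies (a) with $p=2$, so by (1) every
tempered representation has $e=1/2$. The converse is
\cite[Theorem 1]{CHH}. This gives (4).

For (5), assume $t=\min_i e_i(\pi)>0$. Let
$\tau=\tau_1\otimes\cdots\otimes\tau_r$ be irreducible and weakly
contained in $\pi$. Then $e(\tau_i)\ge t$ by (1). Products of
$K_i$-finite vectors show that $\tau$ satisfies (a), hence (b), on $G$
with $p=1/t$. The constants in (b) do not depend on $\tau$, and
$\|\pi(f)\|=\sup_\tau\|\tau(f)\|$. So $\pi$ satisfies (b) too.
\end{proof}

The next lemma takes the place of a spectral gap.

\begin{lemma}\label{lem:exhaust}
There are subrepresentations $\rho_2\subset\rho_3\subset\cdots$ of
$R_0$, with dense union, such that $e_i(\rho_N)\ge1/N$ for all $i$.
\end{lemma}

\begin{proof}
Write $R_0=\int_Y^\oplus\tau_y\,dy$ with $\tau_y$ irreducible. The set
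of $y$ for which $\tau_y$ is trivial on $G_i$ is null, because $R_0$
has no nonzero $G_i$-fixed vector. By (F2) and (F3), $e_i(\tau_y)>0$
for all $i$ and almost all $y$.

Let $Y_N$ be the set where $e_i(\tau_y)\ge1/N$ for all $i$. It is
measurable, since it suffices to test (b) on countably many $q$ and
$f$. Then $\rho_N=\int_{Y_N}^\oplus\tau_y\,dy$ satisfies (b) with
$p=N$ on each $G_i$, and the $Y_N$ exhaust $Y$ up to a null set.
\end{proof}

\section{Intertwining operators}

In this section the local fields are arbitrary.

\begin{thm}\label{thm:vn}
For a representation $\pi$ of $G$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\pi$ is disjoint from $\lambda$.
\item[(ii)] $\Hom_\Gamma(\pi,\sigma)=\Hom_G(\pi,\sigma)$ for every
representation $\sigma$ of $G$.
\item[(iii)] $\pi(\Gamma)''=\pi(G)''$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (i), and let $T\in\Hom_\Gamma(\pi,\sigma)$. Put
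\[
\Phi(g\Gamma)=\sigma(g)T\pi(g)^{-1},\qquad
F_{v,w}(x)=\langle\Phi(x)v,w\rangle,
\]
for $v\in\CH_\pi$, $w\in\CH_\sigma$ and $x\in G/\Gamma$. The functions
$F_{v,w}$ are bounded and continuous, and we have to show that they
are constant. Fix $N$, let $\rho=\rho_N$ be as in Lemma
\ref{lem:exhaust}, and let $Q$ be the orthogonal projection of
$L^2(G/\Gamma)$ onto $\CH_\rho$. It is enough to prove that
$QF_{v,w}=0$.

Write $\bar\rho$ for the representation on the complex conjugate
subspace. It has the same exponents as $\rho$.

\medskip
\textbf{Claim.} Let $\pi'\subset\pi$ and $\sigma'\subset\sigma$ be
subrepresentations such that
\begin{equation}\label{eq:either}
\Hom_G(\pi',\rho\otimes\sigma')=0\qquad\text{or}\qquad
\Hom_G(\sigma',\bar\rho\otimes\pi')=0.
\end{equation}
Then $QF_{v,w}=0$ for all $v\in\CH_{\pi'}$ and $w\in\CH_{\sigma'}$.

\medskip
\textit{Proof of the Claim.} The formula $(Av)(x)=\Phi(x)v$ defines a
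bounded map $A:\CH_\pi\to L^2(G/\Gamma)\otimes\CH_\sigma$. It
intertwines $\pi$ with $R\otimes\sigma$, since
$\Phi(x)\pi(g)=\sigma(g)\Phi(g^{-1}x)$. Let $E$ be the projection onto
$\CH_{\sigma'}$. In the first case of \eqref{eq:either}, the map
$(Q\otimes E)A$ vanishes on $\CH_{\pi'}$. Pairing its second factor
with $w$ gives $QF_{v,w}=0$. In the second case, the same argument for
$T^*$ shows that
$\overline{F_{v,w}}=\langle\Phi(\cdot)^*w,v\rangle$ is orthogonal to
$\overline{\CH_\rho}$. This proves the Claim.

\medskip
We now cut $\pi$ and $\sigma$ into finitely many pieces, any two of
which satisfy \eqref{eq:either}. For $0\le j\le N$ put $t_j=j/(2N)$.
Let $E_{i,j}$ be the projection onto the closed span of all
$G$-subrepresentations of $\pi$ with $e_i\ge t_j$. Then $E_{i,0}=1$,
and we put $E_{i,N+1}=0$. These projections belong to $\pi(G)'$ and
commute with every unitary in $\pi(G)'$, so they commute with each
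other. Hence
\[
\pi=\bigoplus_{a\in\{0,\ldots,N\}^r}\pi_a,
\]
where $\pi_a$ acts on the range of
$\prod_i(E_{i,a_i}-E_{i,a_i+1})$. By Lemma \ref{lem:prop}(1),
$e_i(\pi_a)\ge t_{a_i}$. Moreover
\begin{equation}\label{eq:slice}
\Hom_G(\pi_a,\tau)=0\qquad
\text{if } a_i<N \text{ and } e_i(\tau)\ge t_{a_i+1}.
\end{equation}
Indeed, by polar decomposition, a nonzero intertwining operator would
give a nonzero subrepresentation of $\pi_a$ in the range of
$E_{i,a_i+1}$. Decompose $\sigma=\bigoplus_b\sigma_b$ in the same way,
and fix $a$ and $b$.

Suppose that $a_i\le b_i$ and $a_i<N$ for some $i$. By Lemma
\ref{lem:prop}(2),
\[
e_i(\rho\otimes\sigma_b)\ge\min(1/2,\,t_{b_i}+1/N)\ge t_{a_i+1}.
\]
So $\Hom_G(\pi_a,\rho\otimes\sigma_b)=0$ by \eqref{eq:slice}.
Symmetrically, if $b_i\le a_i$ and $b_i<N$ for some $i$, then
$\Hom_G(\sigma_b,\bar\rho\otimes\pi_a)=0$.

The only remaining case is $a=b=(N,\ldots,N)$. Here Lemma
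\ref{lem:prop}(5) gives $e(\sigma_b)=1/2$ and $e(\rho)\ge1/N$. By
Lemma \ref{lem:prop}(3) and assumption (i), we again have
$\Hom_G(\pi_a,\rho\otimes\sigma_b)=0$. Thus the Claim applies to every
pair $(\pi_a,\sigma_b)$, and (ii) is proved.

Taking $\sigma=\pi$ shows that (ii) implies (iii).

Assume (iii), and suppose that some nonzero subrepresentation $\pi_0$
of $\pi$ embeds in $\lambda$. Restricting operators to $\CH_{\pi_0}$
gives $\pi_0(G)''=\pi_0(\Gamma)''$. Since $\lambda|_\Gamma$ is a
multiple of $\ell^2(\Gamma)$, this algebra is a direct summand of the
group von Neumann algebra of $\Gamma$. So it has a normal tracial
state $\theta$. The function $\chi(g)=\theta(\pi_0(g))$ is continuous
and invariant under conjugation, with $\chi(1)=1$. It vanishes at
infinity, being a uniformly convergent sum of coefficients of
$\lambda$. But each element of the unipotent radical of $P$ has
conjugates tending to $1$. So $\chi=1$ on this closed noncompact
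subgroup, a contradiction. This proves (i).
\end{proof}

An irreducible representation is disjoint from $\lambda$ exactly when
it is not square integrable. We therefore obtain the following.

\begin{corollary}\label{cor:CS}
An irreducible representation $\pi$ of $G$ is irreducible on $\Gamma$
if and only if it is not square integrable. In that case, a
representation $\sigma$ of $G$ contains $\pi$ as soon as
$\sigma|_\Gamma$ contains $\pi|_\Gamma$.
\end{corollary}

$\bullet$ By (iii), a coefficient of a representation disjoint from
$\lambda$ which vanishes on $\Gamma$ vanishes on all of $G$.

\section{Sampling formula}

Here we use only that $\Gamma$ is a lattice in the locally compact
group $G$. Let $\pi$ be a representation of $G$, and realize
$R\otimes\pi$ on $L^2(G/\Gamma,\CH_\pi)$. For $\varphi\in C_c(G)$,
define a bounded operator $S_\varphi$ from $\CH_\pi$ to this space by
\[
(S_\varphi v)(x\Gamma)=\sum_{\gamma\in\Gamma}
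\varphi(x\gamma)\pi(x\gamma)v.
\]
The mean value of $S_\varphi v$ is $\pi(\varphi)v$. So with respect to
$R\otimes\pi=\pi\oplus(R_0\otimes\pi)$, we can write
$S_\varphi v=(\pi(\varphi)v,\,S^0_\varphi v)$.

\begin{thm}\label{thm:sampling} (sampling formula)
Let $f,\varphi\in C_c(G)$ and $h=\varphi^**f*\varphi$. Then
\[
\sum_{\gamma\in\Gamma}h(\gamma)\pi(\gamma)
=\pi(\varphi)^*\pi(f)\pi(\varphi)
+(S^0_\varphi)^*\,(R_0\otimes\pi)(f)\,S^0_\varphi .
\]
\end{thm}

\begin{proof}
The right side is $S_\varphi^*(R\otimes\pi)(f)S_\varphi$. For
$g\in G$ we have
\[
((R\otimes\pi)(g)S_\varphi v)(x\Gamma)
=\sum_{\gamma}\varphi(g^{-1}x\gamma)\pi(x\gamma)v.
\]
Hence $(R\otimes\pi)(f)S_\varphi=S_\psi$, where $\psi=f*\varphi$.
Unfolding the integral over $G/\Gamma$, we find
\begin{align*}
\langle S_\psi v,S_\varphi w\rangle
&=\int_{G/\Gamma}\sum_{\gamma_1,\gamma_2}
\overline{\varphi(x\gamma_1)}\,\psi(x\gamma_2)
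\langle\pi(\gamma_1^{-1}\gamma_2)v,w\rangle\,dx\\
&=\sum_\gamma\Big(\int_G\overline{\varphi(x)}\,\psi(x\gamma)\,dx\Big)
\langle\pi(\gamma)v,w\rangle .
\end{align*}
The integral in parentheses is $(\varphi^**\psi)(\gamma)=h(\gamma)$.
\end{proof}

\begin{corollary}\label{cor:sampling}
If $a\in C^*(G)$ and $(R_0\otimes\pi)(a)=0$, then
$\pi(a)\in C^*_\pi(\Gamma)$.
\end{corollary}

\begin{proof}
The sum in Theorem \ref{thm:sampling} is finite, so it belongs to
$C^*_\pi(\Gamma)$. Fix $\varphi$ and let $f$ tend to $a$ in $C^*(G)$.
The right side converges in norm to
$\pi(\varphi)^*\pi(a)\pi(\varphi)$, which therefore lies in
$C^*_\pi(\Gamma)$. Now let $\varphi$ run through an approximate
identity of $L^1(G)$. Then $\varphi^*a\varphi\to a$ in the norm of
$C^*(G)$, and the assertion follows.
\end{proof}

\section{Tempered representations}

The next result is essentially known from work on $C^*$-simplicity
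(\cite{BCH,Be97}). To cover finite centers and all local fields, we
give a proof by the boundary argument of U.~Haagerup (\cite{Ha}).

\begin{proposition}\label{prop:tempered}
If $\pi$ is irreducible and tempered, then $C^*_\pi(\Gamma)$ has a
faithful tracial state and contains no nonzero compact operator.
\end{proposition}

\begin{proof}
Let $Z$ be the intersection of $\Gamma$ with the center of $G$. It
acts in $\pi$ by a character $\omega$. Since $\pi$ is tempered,
$C^*_\pi(\Gamma)$ is a quotient of $C^*_r(\Gamma)$. Put $X=G/P$. View
a vector state of $\pi$ as a state on $C^*_r(\Gamma)$, and extend it
to a state $\psi$ on $C(X)\rtimes_r\Gamma$. Its restriction to $C(X)$
is a probability measure $\nu$.

Let $x_0\in X$ be the base point, and let $\Omega$ be its open orbit
under the unipotent radical opposite to $P$. Choose $a\in G$ such that
$a^ny\to x_0$ uniformly for $y$ in compact subsets of $\Omega$. Almost
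every $g\in G$ has the following three properties.

(1) $\nu(g\Omega)=1$. This follows from Fubini's theorem, since for
each $y\in X$ we have $g^{-1}y\in\Omega$ for almost every $g$.

(2) The stabilizer of $gx_0$ in $\Gamma$ is $Z$. Indeed $\Gamma$ is
countable. By (F1), a noncentral element of $G_i$ acts nontrivially on
$G_i/P_i$, so its fixed points lie in a proper subvariety, which is a
null set.

(3) There are $n_j\to\infty$ and $h_j\to1$ such that
$\gamma_j=ga^{n_j}h_jg^{-1}$ belongs to $\Gamma$. This is Poincar\'e
recurrence for right translation by $a$ on $\Gamma\backslash G$.

Fix such a $g$ and put $x=gx_0$. By (1) and (3),
$\gamma_j\nu\to\delta_x$. Let $\theta$ be a weak$^*$ cluster point of
the states $\psi(\gamma_j^{-1}\cdot\gamma_j)$. On $C(X)$ it is
evaluation at $x$, so $C(X)$ is in its multiplicative domain. If
$\gamma\in\Gamma\setminus Z$, choose $u\in C(X)$ with $u(x)=1$ and
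$u(\gamma x)=0$. Then
\[
\theta(\gamma)=\theta(u\gamma)=\theta(\gamma\cdot\gamma^{-1}u\gamma)
=\theta(\gamma)u(\gamma x)=0.
\]
On $C^*_r(\Gamma)$, the state $\theta$ is a limit of vector states of
$\pi$. So it factors through $C^*_\pi(\Gamma)$ and equals $\omega$ on
$Z$. Thus
\[
\theta(b)=|Z|\,\theta_0(bp_\omega),\qquad
p_\omega=|Z|^{-1}\sum_{z\in Z}\overline{\omega(z)}\,z,
\]
where $\theta_0$ is the canonical trace of $C^*_r(\Gamma)$. As
$\theta_0$ is faithful and $p_\omega$ is a central projection with
$\pi(p_\omega)=1$, the state $\theta$ is a faithful trace on
$C^*_\pi(\Gamma)$.

Suppose $C^*_\pi(\Gamma)$ contains a nonzero compact operator. Then it
contains a nonzero projection $q$ of finite rank. No factor of $\pi$
is trivial, so the coefficients of $\pi$ vanish at infinity by (F3).
Hence for each $n$ there are $\Gamma$-conjugates $q_1,\ldots,q_n$ of
$q$ with $\|q_jq_l\|\le1/n$ for $j\ne l$. The Schur test gives
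$\|q_1+\cdots+q_n\|\le2$, so $n\theta(q)\le2$ for all $n$. This
contradicts faithfulness.
\end{proof}

\section{Compact operators}

We now combine the sampling formula with section 2.

\begin{proposition}\label{prop:compact}
Let $\pi$ be an irreducible representation of $G$. Assume that, for
some $i$, we have $e_i(\pi)<1/2$ and $e_i(R_0)>0$. Then
$\CK(\CH_\pi)\subset C^*_\pi(\Gamma)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:prop}(2), $e_i(R_0\otimes\pi)>e_i(\pi)$. By Lemma
\ref{lem:prop}(1), $\pi$ is not weakly contained in $R_0\otimes\pi$.
So the kernel $J$ of $R_0\otimes\pi$ in $C^*(G)$ satisfies
$\pi(J)\ne0$. By (F2), $\pi(J)$ is a nonzero closed ideal of
$\CK(\CH_\pi)$, hence all of it. Now apply Corollary
\ref{cor:sampling}.
\end{proof}

To verify the hypothesis on $R_0$, we use two known theorems.
\begin{enumerate}
\item[(F4)] (Gorfine \cite{Go}; see also \cite{Co,BS}.) Let $k_i$ have
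characteristic zero, and let $\rho$ be a representation of $G_i$ which
does not weakly contain the trivial representation. Then for some
$p<\infty$, a dense set of vectors of $\rho$ has coefficients in
$L^p(G_i)$. In our notation, $e(\rho)>0$.
\item[(F5)] (See Bekka and Lubotzky \cite{BL}.) If $r=1$, then $R_0$
does not weakly contain the trivial representation.
\end{enumerate}

\begin{thm}\label{thm:simple}
Assume that $r=1$ and that $k_1$ has characteristic zero. For an
irreducible representation $\pi$ of $G$, we have
$\CK(\CH_\pi)\subset C^*_\pi(\Gamma)$ if and only if $\pi$ is not
tempered.
\end{thm}

\begin{proof}
By (F4) and (F5), $e(R_0)>0$. If $\pi$ is not tempered, then
$e(\pi)<1/2$ by Lemma \ref{lem:prop}(4), and Proposition
\ref{prop:compact} applies. The converse is Proposition
\ref{prop:tempered}.
\end{proof}

The same argument works in families. It shows that the non-tempered
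dual of $G$ splits into finitely many pieces, each of which is a
locally closed part of the unitary dual $\widehat\Gamma$.

\begin{corollary}
Keep the assumptions of Theorem \ref{thm:simple}, and let
$0\le t<t'\le\min(1/2,\,t+e(R_0))$. Then restriction is a
homeomorphism from
\[
Y=\{\pi\in\widehat G:\ t\le e(\pi)<t'\}
\]
onto a locally closed subset of $\widehat\Gamma$.
\end{corollary}

\begin{proof}
The sets $C(s)=\{\pi\in\widehat G:e(\pi)\ge s\}$ are closed, by Lemma
\ref{lem:equiv}(b). Let $\Pi$ be a representation with support $C(t)$,
and let $J\subset C^*(G)$ be the intersection of the kernels of the
members of $C(t')$. Since $e(R_0\otimes\Pi)\ge t'$, the ideal $J$
annihilates $R_0\otimes\Pi$. By Corollary \ref{cor:sampling},
$I=\Pi(J)$ is contained in $C^*_\Pi(\Gamma)$. It is an ideal there,
being stable under left and right multiplication by $\Pi(G)$.

The spectrum of $I$ is $Y$. Hence $Y$ is identified with an open
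subset of the spectrum of $C^*_\Pi(\Gamma)$, which is closed in
$\widehat\Gamma$. The identification sends $\pi$ to the unique
extension of $\pi|_I$ to $C^*_\Pi(\Gamma)$. This extension is
$\pi|_\Gamma$, because $\pi(\gamma a)=\pi(\gamma)\pi(a)$ for $a\in J$.
\end{proof}

\section{General case}

When $r\ge2$, Proposition \ref{prop:compact} asks for a spectral gap
for an individual factor. This is available for congruence lattices.
We reach the other lattices by the following lemma. Its proof is a
shortest expression argument, of the kind used for prime ideals in
crossed products (see \cite{LP}).

\begin{lemma}\label{lem:index}
Let $\Lambda$ be a normal subgroup of finite index in a discrete group
$\Delta$. Let $\pi$ be a representation of $\Delta$ which is
irreducible on $\Lambda$. If $C^*_\pi(\Delta)$ contains a nonzero
compact operator, then $\CK(\CH_\pi)\subset C^*_\pi(\Lambda)$.
\end{lemma}

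\begin{proof}
Put $A=C^*_\pi(\Lambda)$. Let $E:C^*(\Delta)\to C^*(\Lambda)$ be the
conditional expectation. Each $b\in C^*(\Delta)$ equals
$\sum_\delta E(b\delta^{-1})\delta$, where $\delta$ runs over coset
representatives. So every element of $C^*_\pi(\Delta)$ has the form
\[
x=\sum_{j=1}^n a_ju_j,\qquad a_j\in A,\quad u_j\in\pi(\Delta).
\]
Among all such expressions for nonzero compact operators, choose one
with $n$ minimal. Then $a_1\ne0$. After multiplying on the right by
$u_1^{-1}$, we may assume $u_1=1$. For $y\in A$, the operator
\[
a_1yx-xya_1=\sum_{j=2}^n
\big(a_1ya_j-a_j\,u_jya_1u_j^{-1}\big)u_j
\]
is compact. Its coefficients lie in $A$, because $\Lambda$ is normal.
By minimality it is zero.

Since $A$ is irreducible, it is weakly dense in the algebra of bounded
operators. Hence $a_1yx=xya_1$ for every bounded $y$. Choose a vector
$\zeta$ with $\|x\zeta\|=1$, and take
$y=\langle\,\cdot\,,x\zeta\rangle\xi$. Applying both sides to $\zeta$
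gives
\[
a_1\xi=\langle a_1\zeta,x\zeta\rangle\,x\xi,\qquad \xi\in\CH_\pi.
\]
So $a_1$ is a multiple of $x$, and is a nonzero compact operator in
$A$. An irreducible $C^*$-algebra containing a nonzero compact
operator contains all of them (\cite[4.1.10]{Di}).
\end{proof}

\begin{thm}\label{thm:general}
Assume that all $k_i$ have characteristic zero. For an irreducible
representation $\pi$ of $G$, we have
$\CK(\CH_\pi)\subset C^*_\pi(\Gamma)$ if and only if $\pi$ is not
tempered.
\end{thm}

\begin{proof}
By Proposition \ref{prop:tempered} and Theorem \ref{thm:simple}, we
may assume that $r\ge2$ and $\pi$ is not tempered. By Lemma
\ref{lem:prop}(4) and (5), $e_i(\pi)<1/2$ for some $i$.

Margulis' arithmeticity theorem (\cite[Chapter IX]{Ma}) gives a number
field $F$, a simply connected absolutely almost simple $F$-group
$\mathbf H$, and a finite set $S$ of places containing the archimedean
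ones, with two properties. The $G_j$ are identified with the
noncompact factors of $\prod_{v\in S}\mathbf H(F_v)$, and the image
$\Gamma_0$ of $\mathbf H(\mathcal O_S)$ in $G$ is commensurable with
$\Gamma$.

The representation $L^2(G/\Gamma_0)$ of $G$ embeds in
$L^2(\mathbf H(\mathbb A_F)/\mathbf H(F))$. By Clozel's theorem on
property $\tau$ (\cite{Cl}), the trivial representation of $G_i$ is
isolated in the support of the latter. The functions of mean zero on
$G/\Gamma_0$ contain no nonzero $G_i$-fixed vector, so they do not
weakly contain the trivial representation of $G_i$. By (F4),
Proposition \ref{prop:compact} applies to $\Gamma_0$. Thus
$\CK(\CH_\pi)\subset C^*_\pi(\Gamma_0)$.

Choose a subgroup $\Lambda\subset\Gamma\cap\Gamma_0$ which is normal
and of finite index in $\Gamma_0$. It is an irreducible lattice by
(F1), so $\pi|_\Lambda$ is irreducible by Corollary \ref{cor:CS}.
Lemma \ref{lem:index} now gives
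$\CK(\CH_\pi)\subset C^*_\pi(\Lambda)\subset C^*_\pi(\Gamma)$.
\end{proof}

\begin{corollary}\label{cor:char}
Assume that all $k_i$ have characteristic zero. Then $\Gamma$ has a
continuum of pairwise non-proportional infinite characters of type I.
The same holds for every countable subgroup of $G$ containing
$\Gamma$, viewed as a discrete group.
\end{corollary}

\begin{proof}
The group $G_1$ has a continuum of inequivalent non-tempered
irreducible representations of infinite dimension. To recall why, take
a Levi subgroup of semisimple split rank one, with simple root
$\alpha$. It has spherical complementary series with parameter
$s\alpha$ for all small real $s>0$ (\cite{Ko,Mat}). Induce unitarily
to $G_1$, and let $\pi_s$ be the spherical constituent. Its parameter
is the Weyl orbit of $s\alpha$, which is real and nonzero. So the
$\pi_s$ are non-tempered and pairwise inequivalent. For small $s$ they
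are nontrivial, hence infinite dimensional by (F3).

Extend $\pi_s$ trivially to the other factors. By Theorem
\ref{thm:general}, $\mathrm{Tr}\circ\pi_s$ is an infinite character of
$\Gamma$ of type I. By Corollary \ref{cor:CS}, the restrictions
$\pi_s|_\Gamma$ are pairwise inequivalent. Their images contain the
compact operators, so they have distinct kernels in $C^*(\Gamma)$
(\cite[4.1.10]{Di}). The characters are therefore not proportional.
Both inequivalence and the presence of the compact operators pass from
$\Gamma$ to any larger subgroup of $G$.
\end{proof}

\end{document}
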